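# Short cycles in Artin complexes: removing hypotheses from the trees-to-tripods theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hoda and Huang retract the Artin complex of a tree diagram onto an injective or CAT(0) complex, assuming that certain 4-cycles and 6-cycles can be filled in three infinite families of smaller complexes. For Artin groups we remove the 4-cycle hypothesis entirely, which proves a conjecture of Huang. We remove the 6-cycle hypothesis for two of the three families. In the third family we prove Haettel's conjecture on type $D_n$. The resulting nonpositive curvature theorem is unconditional outside one narrow class of trees.

## 1. Introduction

Let $\Lambda$ be a Coxeter diagram with finite vertex set $S$ and edge labels $m_{st}\in\{3,4,\dots,\infty\}$. Let $A$ be its Artin group, with generators $\sigma_s$ and standard parabolic subgroups $A_T$. The *Artin complex* $\Delta=\Delta_\Lambda$ has one vertex of *type* $s$ for each coset $gA_{S\setminus s}$. Vertices span a simplex when their cosets have a common element.

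A *special 4-cycle* is an embedded cycle with types $s,t,s,t$. A *center* is a vertex adjacent to all four of its vertices. A *special 6-cycle* is an embedded cycle with types $s,t_1,s,t_2,s,t_3$ of one of two kinds:

- $s$ is the first vertex, and each $t_i$ the last vertex, of a path whose last edge has label at least 4;
- $s$ is the base, and the $t_i$ are leaves, of a subdiagram with underlying graph $D_n$. The base is the middle vertex if $n=3$, and a leaf farthest from the branch vertex if $n\ge4$.

A *quasi-center* is a vertex adjacent to the three vertices of type $s$.

Call a diagram *elementary* if it is a path with all labels 3, or belongs to one of these families:

- $F_{r,s}$: paths with one label 4 and all other labels 3;
- $H_{r,s}$: paths with one label 5 and all other labels 3;
- $E_{r,s,t}$: tripods with all labels 3.

Say that $\Delta$ has a *nonpositively curved core* if it deformation retracts onto an $A$-invariant subcomplex with an $A$-invariant injective or CAT(0) metric. For Artin groups, the Main Theorem of Hoda and Huang reads as follows.

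**Theorem HH** ([HH, Main Theorem and Theorem 1.5]). *Let $\Lambda$ be a non-elementary tree with at least three vertices. Suppose that, for every elementary induced subdiagram $\Lambda'$, all special 4-cycles of $\Delta_{\Lambda'}$ have centers and all special 6-cycles have quasi-centers. Then $\Delta_\Lambda$ has a nonpositively curved core.*

### Previous results

Huang conjectured that special 4-cycles have centers for every tree [H1, Conjecture 9.18]. This was known for spherical and locally reducible trees and certain combinations of them [H1], and in dimension at most 3 [HP]. It was also known in type $ABI$, that is, when all irreducible spherical subdiagrams have type $A$, $B$ or $I_2$ [HH].

Results on special 6-cycles were known in type $B_n$ [Hae], types $A_n$, $F_4$, $H_3$ [H2], type $ABI$ [HH], and some further low-dimensional cases [H2, HP]. Huang treated the shortest subdiagram at the fork of $D_n$, and proved Haettel's conjecture on $D_n$ for $n\le4$ [H3]. Neither hypothesis of Theorem HH was known for any of the three families as a whole.

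OpenAI has announced a proof of the $K(\pi,1)$-conjecture for all Artin groups [OAI]. As [HH, Remark 1.7] points out, this supersedes the asphericity conclusion of [HH] but not its geometric conclusions. Our results concern the latter.

### New results

**Theorem 1.** *Let $\Lambda$ be a non-elementary tree with at least three vertices. Then $\Delta_\Lambda$ has a nonpositively curved core under the single hypothesis*

> (T) *special 6-cycles have quasi-centers in $\Delta_{\Lambda'}$ for every induced $\Lambda'$ of type $E_{r,s,t}$ with at least five vertices.*

*In particular, no hypothesis is needed if $\Lambda$ has no induced $D_5$. Moreover,* (T) *can be dropped in each of these cases:*

*(a) $\Lambda$ has two edges with labels at least 4;*

*(b) $\Lambda$ has an edge with label at least 6;*

*(c) $\Lambda$ is $\widetilde B_n$ or $\widetilde D_n$.*

**Corollary 2.** *Let $\Lambda$ be any connected non-elementary Coxeter diagram with at least three vertices. Then $A$ acts cocompactly, with stabilizers isomorphic to proper parabolic subgroups, on an injective space, a CAT(0) space, or the Bestvina complex of a Garside groupoid. The only possible exceptions are trees that contain an induced $D_5$ and have all labels 3, apart from at most one label 4 or 5.*

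The corresponding unconditional statement in [HH] is for type $ABI$.

These results follow from two theorems on short cycles. For a path $Q=(s_1,\dots,s_n)$ in a forest $\Lambda$, let $P(Q)$ be the poset of vertices of $\Delta$ with types in $Q$. Here $x<y$ means that $x,y$ are adjacent and the type of $x$ precedes that of $y$. A poset is *upward flag* if any three pairwise upper bounded elements have a common upper bound.

**Theorem 3.** *Let $\Lambda$ be a forest with arbitrary labels, and let $Q$ be a path in it.*

1. *In $P(Q)$, two elements with a lower bound have a meet, and two with an upper bound have a join. If $\Lambda$ is a tree, every special 4-cycle has a center.*
2. *If the last edge of $Q$ has label at least 4, then $P(Q)$ is upward flag.*
3. *For each edge $st$, the graph spanned by the vertices of types $s$ and $t$ has girth at least $2m_{st}$.*

Now let $\Lambda=D_n$, $n\ge3$, consist of a path $s_1,\dots,s_{n-2}$ and two leaves $t,t'$ attached at $s_{n-2}$. Define a poset $P_n$. Its elements of rank $j\le n-2$ are the vertices of type $s_j$. Those of rank $n-1$ are the edges of type $\{t,t'\}$, and those of rank $n$ are the vertices of type $t$ or $t'$. Elements of different ranks are comparable when they lie in a common simplex.

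**Theorem 4** (Haettel's conjecture). *$P_n$ is upward flag for all $n\ge3$.*

We do not prove (T) in general. Theorem 4 covers only some of the special 6-cycles of $D_n$, and we do not treat those of $E_6,E_7,E_8$. We also make no claim about the Shephard groups and abstract complexes considered in [HH].

### Sources of the ideas

Sections 2–4 prove that the sublevel sets of certain height functions are connected. The idea of defining heights by harmonic extension of multiplicities in a framed categorical action comes from [OAI]. We know that work only in outline and use none of its results. We understand that a companion preprint treats intersections of parabolic subgroups, and Lemma 5.1 may overlap with it.

Comparing top cohomology with the Garside order goes back to Brav and Thomas [BT]. Unfolding diagrams is classical [C], and Haettel used it in type $B_n$ [Hae]. The proof of Theorem 4 is independent of the rest and uses rotation numbers of plane curves.

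## 2. Preliminaries

### 2.1. Artin complexes

Write $x\sim y$ if two vertices are equal or adjacent. We use the following standard facts; see [HH, §§2.1–2.3].

**(S1)** $\Delta$ is flag, and its chambers are the elements of $A$. The link of a simplex of type $U$ is the join of the Artin complexes of the components of $\Lambda\setminus U$. In particular, $x\sim y\sim z$ implies $x\sim z$ if the type of $y$ separates the other two types.

**(S2)** If $w\sim x\sim y\sim x'\sim w$, then some $y'$ of the same type as $y$ satisfies $y'\sim w,x,x'$. Hence, if $y$ is the join of $x,x'$ in some $P(Q)$, then $y'=y$ and $w\sim y$.

**(S3)** The subcomplex spanned by the vertices with types in $U$ is connected if $|U|\ge2$, and simply connected if $|U|\ge3$.

### 2.2. Unfoldings

Put $a_{st}=2\cos(\pi/m_{st})$ for an edge $st$, and $a_{st}=0$ otherwise. An *unfolding* of $\Lambda$ is a finite connected simple graph $\Gamma$, not of type $ADE$, with disjoint nonempty independent vertex sets $\Gamma_s$ for $s\in S$. Write $\Gamma_T=\bigcup_{s\in T}\Gamma_s$, and let $N(i)$ be the set of neighbors of $i$. We require weights $d_i>0$ for $i\in\Gamma_S$ such that

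$$\sum_{j\in N(i)\cap\Gamma_t}d_j=a_{st}d_i\qquad(i\in\Gamma_s).\tag{1}$$

We also require each $i\in\Gamma_S$ to have a neighbor $i^\circ\notin\Gamma_S$ that is adjacent to no other vertex of $\Gamma_S$. The same graph then also unfolds every induced subdiagram of $\Lambda$.

Here is the *standard unfolding*. For an edge $e$ with finite label $m$, let $L_e$ be the path $1,\dots,m-1$, where $b$ has weight $\sin(b\pi/m)$. For $m=\infty$, let $L_e$ be a triangle with weights 1. Put $\Gamma_s=\{s\}\times\prod_eL_e$, with product weights. For $e=st$, join $(s,\mathbf b)$ to $(t,\mathbf b')$ if the $e$-coordinates are adjacent in $L_e$ and all other coordinates agree. Finally add the vertices $i^\circ$, and one vertex joined to all $i^\circ$ and to four new leaves.

Replace each $s$ by the product of the commuting reflections indexed by $\Gamma_s$. By (1), the map $\alpha_i\mapsto d_i\alpha_s$ intertwines the two geometric representations, and it preserves the signs of roots. Hence reduced words unfold to reduced words. For spherical $T$, a reduced word for the longest element $w_T$ unfolds to one for the longest element of $\Gamma_T$, since it makes all those simple roots negative. In particular, unfolding respects the braid relations.

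### 2.3. The categorical action

Let $\Pi$ be the completed preprojective algebra of $\Gamma$ over $\mathbb C$. It has idempotents $e_i$, simple modules $S_i$, and idempotent ideals $I_i=\Pi(1-e_i)\Pi$. Let $\mathcal D$ be the derived category of complexes with finite-dimensional total cohomology. Let $\mathcal D^{\le0}$ consist of those with no cohomology in positive degrees. We use the following from [BIRS].

**(P1)** As a left or right module, $S_i$ has a projective resolution $0\to P_i\to\bigoplus_{j\in N(i)}P_j\to P_i\to S_i\to0$, with maps given by the arrows. In particular $\operatorname{Tor}_2(S_i,M)\cong\operatorname{Hom}(S_i,M)$.

**(P2)** For a reduced word $w=i_1\cdots i_r$, the ideal $J_w=I_{i_r}\cdots I_{i_1}$ depends only on $w$ and has finite codimension. It is isomorphic to $I_{i_r}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}I_{i_1}$. The functor $J_w\otimes^{\mathbf L}-$ is an autoequivalence, with inverse $\mathbf R\mathrm{Hom}(J_w,-)$.

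Thus $J_w$ has projective dimension at most one on both sides. The composition factors of $\Pi/J_w$ are $S_i$ with $i$ occurring in $w$.

By unfolding, $A$ acts on the right on isomorphism classes in $\mathcal D$, each element acting by a triangulated functor. For $w$ in the Coxeter group of $\Lambda$, let $\mathbf w\in A$ be its positive lift and $J_w$ the ideal of its unfolding. Then $X\cdot\mathbf w=J_w\otimes^{\mathbf L}X$.

**Lemma 2.1.**

1. *For $j\notin\Gamma_s$ we have $e_j(X\cdot\sigma_s)\cong e_jX$. For $i\in\Gamma_s$ there is an exact triangle $e_iX\to\bigoplus_{j\in N(i)}e_jX\to e_i(X\cdot\sigma_s)$.*
2. *If $X\in\mathcal D^{\le0}$, then $X\cdot\mathbf w\in\mathcal D^{\le0}$ and $H^0(X\cdot\mathbf w)=J_w\otimes H^0(X)$.*
3. *If $T$ is spherical and $B$ is a finite-dimensional module supported on $\Gamma_T$, then $J_{w_T}\otimes B=0$.*

*Proof.* We have $e_jI_i=e_j\Pi$ for $j\ne i$, and (P1) resolves $e_iI_i$. This gives 1. Part 2 is right exactness. For 3, the unfolding of $w_T$ can begin with any $i\in\Gamma_T$. So $J_{w_T}I_i=J_{w_T}$, that is, $J_{w_T}\otimes S_i=0$. Now use right exactness along a composition series. ∎

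### 2.4. Values and harmonic vectors

For $X\in\mathcal D$ put

$$v_s^l(X)=\sum_{i\in\Gamma_s}d_i\dim e_iH^l(X),\qquad
\lambda_s^l(X)=\sum_{i\in\Gamma_s}d_i\sum_{j\in N(i)\setminus\Gamma_S}\dim e_jH^l(X).$$

By Lemma 2.1, $\lambda^l_s$ is $A$-invariant, and $v_s^l(X\cdot g)$ depends only on $gA_{S\setminus s}$. The triangle and (1) give

$$v_s^l(X)+v_s^l(X\cdot\sigma_s)\ \ge\ \lambda_s^l(X)+\sum_t a_{st}v_t^l(X).\tag{2}$$

The alternating sums over $l$ of the two sides are equal.

Fix $X$. The *value* of a vertex $x=gA_{S\setminus s}$ is $v(x)=v_s^0(X\cdot g)$ if $v_s^l(X\cdot g)=0$ for all $l>0$, and $v(x)=\infty$ otherwise. Define $\lambda_s\in[0,\infty]$ from the $\lambda_s^l$ in the same way. Call $x$ *null* for $X$ if $v(x)=0$.

For $T\subset S$, let $\partial T$ be the set of vertices outside $T$ adjacent to $T$. Let $C_T=(2\delta_{st}-a_{st})_{s,t\in T}$. If $T$ is connected and spherical, then $C_T^{-1}$ has strictly positive entries. For such $T$ and a simplex $\tau=\{\tau_r\}_{r\in\partial T}$, define the *harmonic vector*

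$$\eta=C_T^{-1}b,\qquad b_t=\lambda_t+\sum_{r\in\partial T}a_{tr}\,v(\tau_r),$$

with $0\cdot\infty=0$. A coordinate of $\eta$ is finite exactly when all the $\lambda_t$ and $v(\tau_r)$ involved are finite. It is zero exactly when they are all zero.

## 3. Spherical residues

Fix $X$, a connected spherical $T$, and a simplex $\tau$ of type $\partial T$ with finite harmonic vector $\eta$. The link of $\tau$ has $\Delta_T$ as a join factor. For a vertex $y\in\Delta_T$ of type $t$, put $f(y)=v(y)-\eta_t$. Call $y$ *negative* if $f(y)<0$.

**Proposition 3.1.** *Suppose that $\Delta_T$ has a negative vertex.*

*(a) The negative vertices span a connected graph.*

*(b) Every simplex on whose vertices $f$ vanishes has a negative vertex in its link.*

*Proof.* Translate so that the chambers of $\Delta_T$ are the elements of $A_T$.

**Step 1: truncation.** For $U\subset T$, call a module *remote* from $U$ if it vanishes on $\Gamma_U$ and all its neighbors. By Lemma 2.1, $A_U$ preserves the class of complexes with remote cohomology.

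Suppose that all $H^l(X\cdot g)$ with $l>0$ vanish at the neighbors of $\Gamma_U$ outside $\Gamma_U$. Each is then the direct sum of a remote module and a module supported on $\Gamma_U$. By Lemma 2.1, applying $\mathbf w_U$ lowers the largest positive degree occurring on $\Gamma_U$. After finitely many applications, all cohomology in positive degrees is remote from $U$.

Apply this with $U=T$. Discarding the remote part by truncation changes neither $f$ nor $\eta$. So, after a change of base chamber, we may assume $X\in\mathcal D^{\le0}$. Put
$$R=\{g\in A_T: X\cdot g\in\mathcal D^{\le0}\}.$$
Every vertex $y$ with $f(y)<\infty$ lies in a chamber of $R$. To see this, apply the same argument with $U=T\setminus\operatorname{type}(y)$.

**Step 2: $R$ is directed downward.** Write $g\le h$ if $g^{-1}h$ is positive. By Lemma 2.1, $R$ is closed upward.

Let $k\in R$ and $M=H^0(X\cdot k)$. Then $k\mathbf w^{-1}\in R$ if and only if $\operatorname{Ext}^1(J_w,M)=\operatorname{Ext}^2(\Pi/J_w,M)$ vanishes. For $w=s$, this says that $\operatorname{Ext}^2(S_i,M)=0$ for all $i\in\Gamma_s$. Taking composition series, we obtain

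$$k\sigma_s^{-1},\ k\sigma_t^{-1}\in R\ \Longrightarrow\ k\mathbf w_{\{s,t\}}^{-1}\in R.\tag{3}$$

Let $R_k$ be the set of positive $u$ with $ku^{-1}\in R$. It is closed under right divisors. We claim that it is closed under least common multiples for right divisibility.

Let $u,u'\in R_k$ be nontrivial, with least common multiple $z$. We induct on the length of $z$, for all $k$ at once. Choose right divisors $\sigma_s$ of $u$ and $\sigma_t$ of $u'$. Their least common multiple $d$ lies in $R_k$ by (3). Induction at $k\sigma_s^{-1}$ gives $u_1=\operatorname{lcm}(u,d)\in R_k$. Induction at $k\sigma_t^{-1}$ then gives $z=\operatorname{lcm}(u_1,u')\in R_k$.

Any two elements of $R$ have an upper bound $k$, because $T$ is spherical. By the claim, they also have a lower bound in $R$.

**Step 3: apartments.** Let $E$ be the Euclidean space with basis $(\alpha_s)_{s\in T}$ and Gram matrix $C_T$. Let $(\omega_s)$ be the dual basis. For $g\in R$, the *apartment of $g$* is the image of the Coxeter complex under $w\omega_s\mapsto g\mathbf wA_{T\setminus s}$.

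Pull $f$ back and extend it linearly on each Weyl chamber. This gives $f_g:E\to\mathbb R$. We have $\omega_s+s\omega_s=\sum_{t\in T}a_{st}\omega_t$. So (2), minus the equation defining $\eta$, says that $f_g$ is convex across every wall. Hence $f_g$ is convex and positively homogeneous.

Let $g'=g\sigma_t$, and let $y=w\omega_s$ with $\ell(tw)>\ell(w)$. The vertex $y$ of the apartment of $g'$ also belongs to the apartment of $g$. Moreover,

$$f_{g'}(y)\le f_{g'}(ty).\tag{4}$$

Indeed, put $M=H^0(X\cdot g)$. Since $J_t^2=J_t$, the module $J_w\otimes J_t\otimes J_t\otimes M$ surjects onto $J_w\otimes J_t\otimes M$.

**Step 4: a degenerate case.** We claim that, for $g\in R$,

$$f_g(\alpha_t)=f_g(-\alpha_t)=0\ \Longrightarrow\ f_g(\omega_t)+f_g(-\omega_t)=0.\tag{5}$$

For a finite-dimensional module $B$, put $k_B(w\omega_s)=v_s^{-1}(B\cdot\mathbf w)$, and extend linearly on chambers. This nonnegative function measures $\operatorname{Tor}_1(J_w,B)$, which is left exact in $B$. Thus $k_{B'}\le k_B\le k_{B'}+k_{B/B'}$ for $B'\subset B$.

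Let $M=H^0(X\cdot g)$. By the equality of alternating sums in (2), $f_g-k_M$ is linear. Likewise, for $B$ supported on $\Gamma_T$,
$$k_B(y)\ge-\langle y,[B]\rangle,\qquad [B]=\sum_{s}v_s^0(B)\alpha_s.$$
The difference of the two sides measures $J_w\otimes B$. By Lemma 2.1(3), equality holds on the chamber of $w_T$, which contains $-\omega_t$.

Let $B_0$ be the largest submodule of $M$ supported on $\Gamma_T$. For $i\in\Gamma_T$ we have $\operatorname{Tor}_2(S_i,M/B_0)=\operatorname{Hom}(S_i,M/B_0)=0$. Hence $\operatorname{Tor}_1(J_w,M/B_0)=\operatorname{Tor}_2(\Pi/J_w,M/B_0)=0$, and $k_M=k_{B_0}$.

The hypothesis of (5) gives $k_M(\pm\alpha_t)=0$. So $\langle\alpha_t,[B]\rangle=0$ for every submodule $B\subset B_0$. It follows that $B_0$ has no composition factor $S_i$ with $i\in\Gamma_t$. Therefore $k_M(-\omega_t)=\langle\omega_t,[B_0]\rangle=0$. Also $k_M(\omega_t)=0$ by definition. This proves (5).

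**Step 5: connectivity.** Suppose first that $|T|=1$. Let $f_j$ be the value of $f$ at $g\sigma_t^j$, for $g\in R$ and $j\ge0$. Convexity gives $f_j+f_{j+1}\ge0$, and (4) gives $f_1\le f_2\le\cdots$. So $f_j+f_k\ge0$ whenever $j\ne k$. By Steps 1 and 2, one vertex is negative and $f$ is positive at all others. Both assertions follow.

Let $|T|\ge2$. Let $\mathcal N$ and $\mathcal Z$ be the graphs spanned by the vertices with $f<0$ and with $f\le0$. A polygonal path in $\{f_g<0\}$ between two vertices yields a path in $\mathcal N$: choose a negative vertex of each cone whose relative interior it meets. Similarly, a polygonal path in $\{f_g\le0\}\setminus\{0\}$ yields a path in $\mathcal Z$.

Let $g\in R$ and $g'=g\sigma_t$. We show that each vertex of $\mathcal N$ or $\mathcal Z$ in the apartment of $g'$ is joined, within the same graph, to the apartment of $g$. It suffices to treat a vertex $ty$ as in (4). By (4) and convexity, $f_{g'}\le f_{g'}(ty)$ on the segment $[y,ty]$. This suffices unless the segment contains $0$.

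In that case $y$ is a multiple of $\alpha_t$, and $f_{g'}(y)+f_{g'}(-y)\ge0$ forces both values to be zero. So the case arises only for $\mathcal Z$. By (5), $f_{g'}\le0$ at one of $\pm\omega_t$. Since $T$ is connected and $|T|\ge2$, that point is not a multiple of $\alpha_t$. The broken segment through it gives the required path.

Now take finitely many vertices of $\mathcal Z$, one of them negative. By Steps 1 and 2, they lie in chambers above some $g_0\in R$. Iterating the last argument joins them to the apartment of $g_0$, the negative ones within $\mathcal N$. Thus $f_{g_0}$ takes a negative value. By convexity, $\{f_{g_0}<0\}$ and $\{f_{g_0}\le0\}\setminus\{0\}$ are polygonally connected. Hence $\mathcal N$ and $\mathcal Z$ are connected, which proves (a).

**Step 6: proof of (b).** Induct on $|T|$. Suppose that $f(y)=0$ and that $y$ has a negative neighbor. Let $U$ be the component of $T\setminus\operatorname{type}(y)$ containing the type of that neighbor. Since $f(y)=0$, the harmonic vector of $U$ in the link of $y$ is $\eta|_U$. By induction and (S1), every simplex through $y$ on which $f$ vanishes has a negative vertex in its link.

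In particular, having a negative neighbor passes along edges on which $f$ vanishes. Since $\mathcal Z$ is connected, every vertex with $f=0$ has a negative neighbor. This proves (b). ∎

## 4. Connectivity of sublevel sets

Let $\Lambda$ be a tree with root $s$, and fix $X\in\mathcal D$. For a forest, apply what follows to the component of $s$. Put $\partial\emptyset=\{s\}$.

A *cell* is a pair $F=(T,\tau)$. Here $T$ is empty or is a connected spherical set containing $s$, and $\tau$ is a simplex of type $\partial T$. Cells with $T=\emptyset$ are the vertices of type $s$, and we call them *points*. Write $(T,\tau)\le(T',\tau')$ if $T\subset T'$ and $\tau\cup\tau'$ is a simplex. This is a partial order by (S1).

A *path* of cells is a sequence in which consecutive cells are comparable. Any two cells are joined by a path. Indeed, every cell lies above a point, and the points $gA_{S\setminus s}$ and $g\sigma_sA_{S\setminus s}$ lie below a common cell with $T=\{s\}$.

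The *height* $h(F)$ is $v(F)$ for a point, and is $\eta_s$ otherwise. Finite heights are nonnegative integer combinations of finitely many positive numbers. So only finitely many of them lie below any bound. Let $D(F)$ be the set of cells comparable with $F$ and of smaller height. It splits into the part $D^+(F)$ above $F$ and the part $D^-(F)$ below $F$.

**Theorem 4.1.**

*(i) For $\theta<\infty$, any two cells of height at most $\theta$ are joined by a path of such cells.*

*(ii) If $h(F)$ is finite and is not the minimum height, then $D(F)\ne\emptyset$.*

*Proof.* We induct on $|S|$, for all unfoldings and all $X$. Let $F=(T,\tau)$ have finite height. We first describe the cells comparable with $F$.

**Cells below $F$.** Let $\rho$ be a nonempty simplex of $\Delta_T$, none of whose types is a descendant of another. Deleting these types and their descendants from $T$ gives a cell $F[\rho]<F$. Its simplex consists of $\rho$ and part of $\tau$. All cells below $F$ arise in this way. Subtracting the two harmonic equations gives

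$$h(F[\rho])-h(F)=\sum_{y\in\rho}c_yf(y),\qquad c_y>0,\tag{6}$$

with $f$ as in Section 3.

**Cells above $F$.** Let $u$ be the vector equal to $\eta$ on $T$, and to $v(\tau_t)$ at $t\in\partial T$. For a child $r$ of $t\in\partial T$, let $\Lambda_r$ be the subtree rooted at $r$. Its Artin complex is a join factor of the link of $\tau$, and the induction hypothesis applies to it.

A *branch at $t$* is a tuple $G=(G_r)$ consisting of one cell of $\Lambda_r$ for each child $r$ of $t$. Its *slope* is
$$\epsilon(t,G)=\lambda_t+a_{tp}u_p+\sum_ra_{tr}h(G_r)-2u_t.$$
Here $p$ is the parent of $t$, and that term is omitted if $t=s$.

A cell $F'=(T',\tau')>F$ is obtained by choosing branches at a nonempty subset of $\partial T$. The set $T'$ is the union of $T$, the chosen vertices $t$, and the sets belonging to the cells $G_r$. The only constraint is that $T'$ be spherical.

If a slope is infinite, so is $h(F')$. Otherwise, extend $u$ over $T'$ by the harmonic vectors of the $G_r$. Then $C_{T'}u=b'-\sum_t\epsilon_t\delta_t$. Here $b'\ge0$ is the boundary vector of $F'$, the $\epsilon_t$ are the chosen slopes, and the $\delta_t$ are coordinate vectors. Therefore

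$$h(F')-h(F)=\sum_t(C_{T'}^{-1})_{st}\,\epsilon_t.\tag{7}$$

If all the chosen slopes are nonpositive and one is negative, then $T'$ is automatically spherical. Indeed, $u\ge0$, and $C_{T'}u$ is nonnegative and nonzero. Pairing with the positive Perron–Frobenius eigenvector shows that the least eigenvalue of $C_{T'}$ is positive.

**Claim 1.** *$D(F)$ is connected or empty.*

By (7), each cell in $D^+(F)$ lies above a cell of $D^+(F)$ with a single branch. Two branches of negative slope at different vertices combine to a cell in $D^+(F)$. The branches of negative slope at a fixed $t$ form a connected set: by (i) for $\Lambda_r$, move each $G_r$ in turn to a fixed cell of minimum height, never exceeding its initial height. So $D^+(F)$ is connected or empty.

By (6), each cell in $D^-(F)$ lies below $F[y]$ for some negative vertex $y$. For adjacent negative vertices $y,y'$, the cells $F[y]$ and $F[y']$ are either comparable or both above $F[\{y,y'\}]\in D^-(F)$. So $D^-(F)$ is connected or empty, by Proposition 3.1(a).

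Finally, each cell of $D^-(F)$ lies below each cell of $D^+(F)$. This proves Claim 1.

**Claim 2.** *Let $F<F'$ have equal finite heights. If either of $D(F)$, $D(F')$ is nonempty, then they intersect.*

Clearly $D^-(F)\subset D(F')$ and $D^+(F')\subset D(F)$. Two cases remain.

Suppose $D^+(F)\ne\emptyset$, and choose a branch $G$ of negative slope, at $t$. If a branch of $F'$ has negative slope, the cell with just that branch lies in both sets. Otherwise all slopes of $F'$ are zero, by (7). If $F'$ has no branch at $t$, add $G$ to it. If it has a branch $G'$ at $t$, then $h(G'_r)>h(G_r)$ for some $r$. By (ii) for $\Lambda_r$, we can replace $G_r'$ by a comparable cell of smaller height. Either operation produces a cell in $D(F)\cap D(F')$.

Suppose $D^-(F')\ne\emptyset$. Write $F=F'[\rho]$, and use the function $f$ of $F'$. If $\rho$ has a negative vertex $y$, take $F'[y]$. Otherwise $f$ vanishes on $\rho$ by (6), and Proposition 3.1(b) gives a negative vertex $y$ in its link. If the type of $y$ lies in $T$, take $F[y]$. If not, that type is a descendant of the type of some $y_0\in\rho$, and we take $F'[(\rho\setminus y_0)\cup y]$. By (6), the chosen cell lies in both sets. This proves Claim 2.

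**Lowering paths.** Consider a path of finite heights whose maximum height exceeds the heights of both ends. Take a maximal run of cells at the maximum height. The preceding cell belongs to the set $D$ of the first cell in the run, and the following cell to that of the last. By Claims 1 and 2, the sets $D$ along the run are nonempty and connected, and consecutive ones intersect. So the run can be replaced by cells of smaller height. After finitely many such steps, no height exceeds the larger of the two end heights.

To prove (i), it remains to find a path of finite heights. Any given path has finite heights for the shift $X[N]$ when $N$ is large. For $N\ge1$, its ends have height zero for $X[N]$. Lowering then gives a path of height zero for $X[N]$, and such a path has finite heights for $X[N-1]$. Descend to $N=0$.

For (ii), join $F$ to a lower cell by a path of heights at most $h(F)$. The cell just before the first drop has nonempty $D$. Claim 2 carries this back to $F$. ∎

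## 5. Proof of Theorem 3

Throughout this section $\Lambda$ is a forest. For a vertex $y=gA_{S\setminus t}$, choose $i\in\Gamma_t$ and put $Y_y=S_{i^\circ}\cdot g^{-1}$. This object has $\lambda_t>0$.

**Lemma 5.1.** *A vertex $x$ is null for $Y_y$ if and only if $x\sim y$.*

*Proof.* By Lemma 2.1, $A_{S\setminus t}$ fixes $S_{i^\circ}$. So $Y_y\cdot k\cong S_{i^\circ}$ for every chamber $k$ containing $y$. This proves "if".

For the converse, induct on $|S|$. Let $x$ be null, of type $s$, and root its component at $s$. By Theorem 4.1, cells of height zero join $x$ to a point $x_0\sim y$. Comparable cells lie above a common point. So it suffices to show the following for a cell $(T,\tau)$ of height zero with $T\ne\emptyset$: if one point $x_1$ below it satisfies $x_1\sim y$, then all do.

We have $t\notin T$, because $\lambda_t>0$. Thus $y$ and $\tau$ lie in the link of $x_1$, which is a copy of $\Delta_{\Lambda\setminus s}$. The vertices of $\tau$ are null, so by induction $\tau\cup\{y\}$ is a simplex. Since $t\notin T$, (S1) shows that every point below $(T,\tau)$ is adjacent to $y$. ∎

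**Lemma 5.2.** *Let $Q=(s_1,\dots,s_n)$ be a path, and let $X$ have $\lambda_{s_n}>0$. If the null elements of $P(Q)$ form a nonempty downward closed set, then this set has a greatest element.*

*Proof.* Root at $s_1$. No cell $(T,\tau)$ of height zero has $s_n\in T$. If $n=1$, all such cells are points, so Theorem 4.1 shows that there is only one.

Let $n>1$, and let $x$ be a null point. By induction in the link of $x$, there is a greatest null element $m(x)\ge x$. If $x,x'$ lie below a common null element, then $x'\le m(x)$ and $x\le m(x')$, so $m(x)=m(x')$.

For a cell $(T,\tau)$ of height zero, let $s_j$ be the first vertex of $Q$ outside $T$. The vertex of $\tau$ of type $s_j$ is null and lies above all points of the cell. So $m$ is constant on the points of the cell. By Theorem 4.1, it is constant on all null points. Every null element lies above a null point, so this constant is the greatest element. ∎

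### Part 1

Let $y,y'\in P(Q)$ have a lower bound, and have types $s_k,s_{k'}$ with $k\le k'$. By Lemma 5.1, the elements of $P(s_1,\dots,s_k)$ that are null for $Y_y\oplus Y_{y'}$ are exactly the common lower bounds. Lemma 5.2 gives their meet. Reversing $Q$ gives joins.

For a special 4-cycle $x,y,x',y'$, use the path between its two types. The meet of $y,y'$ is a center.

### Unfolding one edge

Let $e=st$ have finite label $m$. Define a diagram $\Lambda^e$ on $S\times\{1,\dots,m-1\}$ as follows. For each edge $rr'\ne e$, join $(r,b)$ to $(r',b)$ with label $m_{rr'}$. Join $(s,b)$ to $(t,b\pm1)$ with label 3. The latter edges form two disjoint paths, so $\Lambda^e$ is a forest.

The standard unfolding $\Gamma$ of $\Lambda$ also unfolds $\Lambda^e$: partition each $\Gamma_r$ by the $e$-coordinate, and omit the $e$-factor from the weights. The homomorphism $\phi(\sigma_r)=\prod_b\sigma_{(r,b)}$ is compatible with the two actions on $\mathcal D$.

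For $x=gA_{S\setminus r}$, let $x^b$ be the vertex of type $(r,b)$ of the chamber $\phi(g)$. Then $x\sim y$ implies $x^b\sim y^c$ for all $b,c$. For any object, $x$ is null if and only if all the $x^b$ are null.

If $z\in\Delta_{\Lambda^e}$ has type $(r,c)$, then $Y_z$ has $\lambda_r>0$ for $\Lambda$. By Lemma 5.1 for $\Lambda^e$,

$$x\text{ is null for }Y_z\iff x^b\sim z\text{ for all }b.\tag{8}$$

In particular, $x\mapsto x^c$ is injective. Indeed, if $x^c=x'^c=z$, then both $x$ and $x'$ are null for $Y_z$, and Lemma 5.2 with $n=1$ gives $x=x'$.

### Part 3

If $m_{st}=\infty$, the graph is the Bass–Serre tree of $A=A_{S\setminus s}*_{A_{S\setminus\{s,t\}}}A_{S\setminus t}$.

Otherwise, suppose that $(x_i)_{i\in\mathbb Z/2k}$ is an embedded cycle with $2\le k\le m-1$ and $x_0$ of type $s$. Work in the poset of the path $(s,1),(t,2),(s,3),\dots$ of $\Lambda^e$. It contains $x_i^b$ whenever $i+b$ is odd.

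The elements $x_{i-1}^b$ and $x_{i+1}^b$ are distinct, and $x_i^{b+1}$ is an upper bound one rank higher. So it is their join. By induction on $b$, whenever $i+k$ is odd,
$$x_i^k=x_{i-k+1}^1\vee x_{i-k+3}^1\vee\dots\vee x_{i+k-1}^1.$$
The right side involves all $k$ even indices, so it does not depend on $i$. Thus $x_i^k=x_{i+2}^k$, contradicting injectivity.

### Part 2

Let $e=s_{n-1}s_n$ have label $m\ge4$, and let $x_1,x_2,x_3\in P(Q)$ be pairwise upper bounded. We may assume that none has type $s_n$, since such an element is itself a common upper bound.

If $m=\infty$, consider the Bass–Serre tree of $e$. By (S1) and (S3), its vertices $y$ with $y\sim x_i$ span a subtree. These three subtrees meet pairwise, so they share a vertex. That vertex is an upper bound.

Let $m$ be finite. For each $i,j$, choose $y_{ij}\ge x_i,x_j$ of type $s_n$. For odd $b\ge3$ we have $x_i^1\sim y_{ij}^2\sim x_j^b$, so $x_i^1\sim x_j^b$ by (S1). Consider the path
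$$(s_1,1),\dots,(s_{n-1},1),\ (s_n,2),\ (s_{n-1},3),\dots,(s_1,3).$$
In its poset, $x_i^1\le x_j^3$ for all $i,j$. By Part 1, the join $z=x_1^1\vee x_2^1\vee x_3^1$ exists. Let its type be $(s_k,c)$. Since $x_i^1\le z\le x_i^3$, every $x_i$ belongs to $P(s_1,\dots,s_k)$.

We claim that $x_j^b\sim z$ for all $j$ and $b$. For $b=1$ this is clear. For odd $b\ge3$, apply (S2) twice. For even $b$, the two types lie in different components of $\Lambda^e$. By (8), all three $x_j$ are null for $Y_z$.

The null elements of $P(s_1,\dots,s_k)$ are downward closed. To see this, let $y'<y$ with $y$ null of type $s_i$. If $i=k$, then $y^c=z$, so $y'^b\sim z$ for all $b$. If $i<k$, then $y'^b\sim y^b\sim z$, and (S1) gives $y'^b\sim z$.

Lemma 5.2 now gives a common upper bound of $x_1,x_2,x_3$. ∎

## 6. Proof of Theorem 4

**Reduction to cosets.** Let $G=A\rtimes\langle\iota\rangle$, where the involution $\iota$ exchanges $\sigma_t$ and $\sigma_{t'}$. Put $b_j=\sigma_{s_j}$ for $j\le n-2$, $b_{n-1}=\sigma_t$ and $b_n=\iota$. Eliminating $\sigma_{t'}$ from the presentation shows that $G$ is the Artin group of type $B_n$ modulo $b_n^2=1$.

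That Artin group is $F_n\rtimes\mathrm{Br}_n$, with Artin's action of the braid group on the free group [CP]. Hence
$$G=K\rtimes\mathrm{Br}_n,\qquad K=\langle\xi_1,\dots,\xi_n\mid\xi_i^2\rangle,\qquad\xi_n=\iota.$$

Let $G_j=\langle b_i:i\ne j\rangle$. The elements of $P_n$ of rank $j$ are the cosets of $G_j$, and comparability is nonempty intersection. In particular, the maximal elements form $G/\mathrm{Br}_n=K$. Put $K_j=\langle\xi_{j+1},\dots,\xi_n\rangle$, so that $G_j\mathrm{Br}_n=K_j\mathrm{Br}_n$. For $\kappa\in K$ and $\beta\in\mathrm{Br}_n$, the maximal elements above $\kappa\beta G_j$ form the coset $\kappa\,\beta(K_j)$.

So it suffices to prove that three pairwise intersecting cosets $\kappa_i\,\beta_i(K_{j_i})$, with $1\le j_i\le n-1$, have a common element.

**Convex regions.** The group $K$ is the orbifold fundamental group of a disc $O$ with $n$ cone points of order two, based at a boundary point $*$. The braid group acts by mapping classes. Hence $\beta_i(K_{j_i})$ is the orbifold fundamental group of a subdisc $D_i\ni *$, cut off by a properly embedded arc $c_i$ with cone points on both sides. Choose the six endpoints distinct, with the three initial points just to one side of $*$ and the three terminal points just to the other.

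Since $n\ge3$, $O$ has a hyperbolic metric with geodesic boundary. Its universal cover $p:H\to O$ is a convex subset of the hyperbolic plane. Identify $p^{-1}(*)$ with $K$. The $i$-th coset is then the set of lifts of $*$ in one component $\widetilde D_i$ of $p^{-1}(D_i)$.

Replace each lift of $c_i$ by the geodesic with the same endpoints. For fixed $i$, these geodesics are disjoint and separate $\partial H$ as before. None passes through a lift of a cone point, since it would then meet its image under the half-turn, which is a different lift. So we may assume that $c_i$ is an embedded geodesic arc avoiding the cone points, and that $\widetilde D_i$ is convex. After moving an endpoint slightly, the three arcs cross transversely and have no triple point.

Give $O$ its conformal smooth structure, so that $p$ has the local form $z\mapsto z^2$ over each cone point. Identify $O$ with a plane rectangle with rounded corners. Do this so that $*$ is on the bottom side and each $c_i$ runs from the left side to the right side. Then $D_i$ lies to the right of the oriented arc $c_i$.

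Let $\theta_i:c_i\to\mathbb R$ be the continuous tangent angle with initial value in $(-\pi/2,\pi/2)$. Choose lifts $*_{ij}\in\widetilde D_i\cap\widetilde D_j$ of $*$. Call a crossing $q\in c_i\cap c_j$ *good* if it has a lift in $\widetilde D_i\cap\widetilde D_j$.

**Lemma 6.1.** *A closed curve made of forward subarcs of the $c_i$, all of whose corners are good crossings, has rotation number zero.*

*Proof.* Let $q$ be a good crossing. The geodesic from $*_{ij}$ to the lift of $q$ meets the lifts of $c_i\cup c_j$ only at its end. So there is a smooth embedded arc $\gamma$ from $*$ to $q$ that meets $c_i\cup c_j$ only at $q$, and transversely. Let $\varphi$ be its final tangent angle, continued from an initial value in $(0,\pi)$.

Consider the simple closed curve that follows $\partial O$ from the start of $c_i$ to $*$, then follows $\gamma$, and returns backward along $c_i$. By Hopf's Umlaufsatz, its exterior angle at $q$ equals $\theta_i(q)+\pi-\varphi$. This angle lies in $(0,\pi)$, so $0<\varphi-\theta_i(q)<\pi$. The same holds for $j$, and therefore $|\theta_i(q)-\theta_j(q)|<\pi$.

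Thus the exterior angle on passing from $c_i$ to $c_j$ at $q$ is exactly $\theta_j(q)-\theta_i(q)$. The total turning of the given curve telescopes to zero. ∎

**The three regions meet.** Suppose that $\widetilde D_1\cap\widetilde D_2\cap\widetilde D_3=\emptyset$. Let $\Theta$ be the geodesic triangle with vertices $*_{12},*_{23},*_{13}$. Each $\widetilde D_i$ contains one side. Three closed sets that cover a triangle and contain its respective sides have a common point, by Sperner's lemma. So some $o\in\Theta$ lies in none of the $\widetilde D_i$.

For each $i$, a lift of $c_i$ in the boundary of $\widetilde D_i$ separates $o$ from $\widetilde D_i$. Take the closed half-plane that it bounds on the side of $o$. The intersection of these three half-planes is convex, contains $o$, and misses $\partial\Theta$. It is therefore a compact triangle $\Theta'$ inside $\Theta$.

The triangle $\Theta'$ lies to the left of each of the three lifts, and its corners lie in the sets $\widetilde D_i\cap\widetilde D_j$. By Lemma 6.1, $p(\partial\Theta')$ has rotation number zero. But the argument principle, applied to the derivative of $p$, shows that this number is 1 plus the number of branch points in $\Theta'$. This is a contradiction.

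**The intersection contains a lift of $*$.** The nonempty convex set $\widetilde D_1\cap\widetilde D_2\cap\widetilde D_3$ is a component of $p^{-1}(D_1\cap D_2\cap D_3)$. So it maps onto a component $\Omega$ of $D_1\cap D_2\cap D_3$. If $*\in\Omega$, we are done.

Otherwise $\Omega$ misses $\partial O$, because $D_1\cap D_2\cap D_3\cap\partial O$ is an interval containing $*$. A boundary component of $\Omega$, oriented with $\Omega$ on its right, is then a simple closed curve made of forward subarcs with good corners. Its rotation number is $\pm1$ by the Umlaufsatz and $0$ by Lemma 6.1. This contradiction proves Theorem 4. ∎

## 7. Proofs of Theorem 1 and Corollary 2

### Under hypothesis (T)

We verify the hypotheses of Theorem HH. Special 4-cycles have centers by Theorem 3(1). The only tripod not covered by (T) is $D_4$. Up to a diagram symmetry, its special 6-cycles have all $t_i\in\{t,t'\}$, so Theorem 4 gives quasi-centers; see also [H3].

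It remains to treat elementary paths. Special 6-cycles of the first kind have quasi-centers by Theorem 3(2). One of the second kind involves three consecutive types $a,b,c$. It has vertices $x_1,x_2,x_3$ of type $b$, and vertices $y_{ij}\sim x_i,x_j$ of type $a$ or $c$.

If the path has a label 4 or 5, name the types so that this edge is $bc$ or lies beyond $c$. Let $Q$ run from $a$ to the far end of that edge. Otherwise put $Q=(a,b,c)$. Work in $P(Q)$.

- Suppose that $y_{12},y_{23}$ have type $a$ and $y_{13}$ has type $c$. Then $x_2=y_{12}\vee y_{23}\le y_{13}$, so $y_{13}$ is a quasi-center. The other mixed cases are symmetric or dual.
- Suppose that the $y_{ij}$ have the same type and all labels are 3. The cycle has a center by [H2, Theorem 1.2]. That theorem gives centers in type $A_n$ for all embedded 6-cycles alternating between two adjacent types.
- Suppose that the $y_{ij}$ have the same type and there is a label 4 or 5. If their type is $c$, Theorem 3(2) gives an upper bound of the $x_i$. If it is $a$, the same theorem gives an upper bound of the $y_{ij}$. This also bounds their pairwise joins, which are the $x_i$. In both cases the bound is a quasi-center.

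Theorem HH now applies. Every tripod in (T) contains an induced $D_5$, so (T) is vacuous when $\Lambda$ contains none.

### Cases (a), (b) and (c)

These cases do not use Theorem HH. Write $\Delta_{\Lambda,Q}$ for the subcomplex spanned by the vertices with types in $Q$.

We use Haettel's criterion, in the form given in [HH, Theorem 2.38 and Remark 2.39]. Consider a simply connected typed flag complex whose vertices are partially ordered by adjacency and a total order on the types. Suppose that each set $V_{\ge x}$ of vertices above $x$ is bowtie free and upward flag, and that each $V_{\le x}$ satisfies the dual conditions. Then the $\ell^\infty$ orthoscheme metric is injective. Here *bowtie free* means that whenever $x_1,x_2<y_1,y_2$, some $z$ satisfies $x_1,x_2\le z\le y_1,y_2$.

In case (a), choose a path $Q$ whose first and last edges are distinct and have labels at least 4. By (S3), and Theorem 3 for $Q$ and its reverse, $\Delta_{\Lambda,Q}$ satisfies the criterion. So it is injective.

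In case (b), choose $Q=(r,s,t)$ with $m_{st}\ge6$. Give each triangle of $\Delta_{\Lambda,Q}$ the angles $\pi/6,\pi/2,\pi/3$ at its vertices of types $r,s,t$. By (S1) and Theorem 3(3), the corresponding links have girth at least $12,4,6$. By (S3) and the link condition, $\Delta_{\Lambda,Q}$ is CAT(0).

In both cases $\Delta_{\Lambda,Q}$ is contractible. By [HH, Lemma 2.11], $\Delta_\Lambda$ deformation retracts onto it provided that $\Delta_{\Lambda\setminus U}$ is contractible for every nonempty $U\subset S\setminus Q$. This holds by induction on $|S|$, because $\Delta_{\Lambda\setminus U}$ has as a join factor the Artin complex of a smaller tree containing $Q$.

In case (c), [HH, Propositions 4.5 and 4.8] reduce Haettel's criterion for a subdivision of $\Delta_\Lambda$ to two statements. The poset of type $B_n$ must be bowtie free and upward flag, which is part of Theorem 3. The poset $P_n$, whose order is reversed in [HH], must have the same two properties. It is bowtie free by [HH, Theorem 2.36 and Lemma 4.2], and upward flag by Theorem 4. So $\Delta_\Lambda$ itself has an invariant injective metric. This completes the proof of Theorem 1. ∎

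### Proof of Corollary 2

For trees, apply Theorem 1. The action on an invariant subcomplex of $\Delta$ is cocompact, and its stabilizers are proper parabolic subgroups.

If $\Lambda$ contains a cycle, [H4, Theorem 1.3] gives the required action on a Bestvina complex, provided that special 4-cycles have centers for every induced tree subdiagram. This is Theorem 3(1). ∎
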